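# Uniform boundary stabilization and sharp Helmholtz estimates on arbitrary Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the wave equation with an absorbing boundary condition is exponentially stable on every bounded Lipschitz domain. We also prove that the Helmholtz interior impedance problem satisfies the sharp wavenumber-independent estimate on every such domain, which settles an open problem. The method extends to variable coefficients and to symmetric hyperbolic systems of constant rank, including Maxwell's equations and anisotropic elasticity. The main tool is a one-sided convolution multiplier that vanishes on the boundary and is skew-adjoint except at frequencies where the equation is elliptic.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$, $n\ge2$, is a bounded connected open set that is locally the epigraph of a Lipschitz function. Its outward normal is $\nu$ and its surface measure is $\sigma$. We write $\|\cdot\|$ and $\|\cdot\|_\partial$ for volume and surface $L^2$ norms, and $\|u\|_{1,k}=\|\nabla u\|+|k|\|u\|$. Inner products are linear in the first argument.

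Kurula and Zwart [KZ] showed that boundary-damped wave equations on such domains generate contraction semigroups. The basic example is
$$u_{tt}=\Delta u\ \text{ in }\Omega,\qquad \partial_\nu u+u_t=0\ \text{ on }\partial\Omega .$$
Does its energy decay exponentially? The frequency-domain form of the question is whether
$$-\Delta u-k^2u=f,\quad \partial_\nu u-iku=g\qquad\Longrightarrow\qquad \|u\|_{1,k}\le C(\|f\|+\|g\|_\partial), \tag{1}$$
with $C$ independent of $k\ge1$.

### Previous results

- **Star-shaped domains.** Estimate (1) holds on Lipschitz domains that are star-shaped with respect to a ball, by the Rellich multiplier argument of Melenk [M] and Cummings–Feng [CF]. For the time-domain multiplier method see Lagnese [La].
- **Smooth domains.** Exponential decay is due to Bardos–Lebeau–Rauch [BLR] and Lasiecka–Triggiani [LT]. Baskin–Spence–Wunsch [BSW] deduced (1). The low-regularity propagation theory of Burq–Dehman–Le Rousseau [BDL], for Dirichlet conditions, assumes a $C^2$ boundary.
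- **General Lipschitz domains.** The best bound known to us is Spence's $\|u\|_{1,k}\le C(k\|f\|+k^{1/2}\|g\|_\partial)$, for $n=2,3$ [S]. The validity of (1) is recorded as open in [DMS, Remark 2.15]. For the Kurula–Zwart system, Jacob–Skrepek [JS] proved semi-uniform stability, without a rate.
- **Systems.** For Maxwell's equations, uniform results are known on smooth domains [Ph] and on star-shaped Lipschitz domains [CMS]. On general Lipschitz domains, Skrepek–Waurick [SW] obtained semi-uniform stability. For elasticity on such domains, Brown–Gallistl [BG] obtained bounds that lose powers of $k$.

### New results

Split $\partial\Omega$ into disjoint measurable sets $\Gamma_0$ (Dirichlet) and $\Gamma_1$ (damped). Let $H^1_{\Gamma_0}$ consist of the $H^1(\Omega)$ functions with zero trace on $\Gamma_0$. We impose a geometric condition only at the Dirichlet part.

**(D)** There is a smooth real vector field $X$ with $DX+DX^{\mathsf T}>0$ on $\overline\Omega$ such that $\operatorname{ess\,limsup}_{x'\to x}X(x')\cdot\nu(x')\le0$ for every $x\in\overline{\Gamma_0}$.

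*If $\Gamma_0=\emptyset$, then (D) holds for every $\Omega$, with $X(x)=x$.*

A *damping* is a bounded operator $Q$ on $L^2(\Gamma_1)$ with $\operatorname{Re}\langle Qg,g\rangle\ge c\|g\|_\partial^2$ for some $c>0$. It need not be local.

**Theorem 1.** *Assume (D) and let $k_0>0$. Suppose that $k\in\mathbb R$, $|k|\ge k_0$, and that $u\in H^1_{\Gamma_0}$ satisfies*
$$\langle\nabla u,\nabla\phi\rangle-k^2\langle u,\phi\rangle=\langle f,\phi\rangle+\langle g,\phi\rangle_\partial\qquad(\phi\in H^1_{\Gamma_0}), \tag{2}$$
*with $f,g\in L^2$. Then, with $C$ independent of $k$,*
$$\|u\|_{1,k}\le C\big(\|f\|+\|g\|_\partial+|k|\|u\|_\partial\big). \tag{3}$$
*For every damping $Q$, the problem*
$$-\Delta u-k^2u=f,\qquad u=0\text{ on }\Gamma_0,\qquad \partial_\nu u-ikQu=g\text{ on }\Gamma_1$$
*has a unique weak solution, and $\|u\|_{1,k}\le C(\|f\|+\|g\|_\partial)$. In particular, (1) holds on every bounded Lipschitz domain.*

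The dependence on $k$ in (1) is optimal [S, Lemma 4.12]. Estimate (3) also gives a uniform lower bound $\|u\|_\partial\ge c\|u\|$ for the Neumann eigenfunctions of any Lipschitz domain.

We next consider systems. Let $D=-i\nabla$, and let $P(\xi)=\sum P_j\xi_j$ have constant Hermitian coefficients and rank independent of $\xi\in\mathbb R^n\setminus\{0\}$. Let $M$ be a positive definite Hermitian $C^1$ matrix function on $\mathbb R^n$. We may take $M$ constant outside a compact set. For scalar $a(x,\xi)$, put
$$p(x,\xi)=P(\xi)-M(x),\qquad \{p,a\}=\sum_j\big(P_j\,\partial_{x_j}a+\partial_{x_j}M\,\partial_{\xi_j}a\big).$$
Rays trapped by the medium must be excluded. We use an escape function.

**(E)** There is a real $a\in C^1(\mathbb R^{2n})$ such that $\zeta^*\{p,a\}(x,\xi)\zeta>0$ whenever $x\in\overline\Omega$ and $0\ne\zeta\in\ker p(x,\xi)$.

Taking $a=x\cdot\xi$ shows that (E) holds if $M+x\cdot\nabla M>0$ on $\overline\Omega$. In particular, *it holds for every constant $M$*.

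The scalar equation $\rho u_{tt}=\operatorname{div}(T\nabla u)$ of [KZ], with $T$ real symmetric, corresponds to
$$P(\xi)=-\begin{pmatrix}0&\xi^{\mathsf T}\\ \xi&0\end{pmatrix},\qquad M=\begin{pmatrix}\rho&0\\0&T^{-1}\end{pmatrix}. \tag{4}$$
In this case we can use the nontrapping condition itself.

**(N)** There is $\ell>0$ such that no Hamiltonian trajectory of $H=\xi\cdot T(x)\xi-\rho(x)$ in $\{H=0\}$ stays over $\overline\Omega$ for time $\ell$.

Suppose that $U$ and $P(D)U$ lie in $L^2(\Omega)$. We write $P(\nu)U=g\in L^2(\partial\Omega)$ if $P(D)(1_\Omega U)=1_\Omega P(D)U+ig\sigma$ in distributions.

**Theorem 2.** *Assume (E), or assume (4) and (N). There are $C$ and $k_1$ such that*
$$\|U\|\le C\big(\|(P(D)-kM)U\|+\|P(\nu)U\|_\partial\big) \tag{5}$$
*for all real $|k|\ge k_1$ and all such $U$. No boundary condition is imposed.*

Finally we consider three evolution problems for $U=(U_1,U_2)$. In each, $M=\operatorname{diag}(M_1,M_2)$ is real.

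| System | $\mathcal L$ | $\mathcal V$ | $\gamma$ |
|---|---|---|---|
| Waves | $\nabla$ | $H^1_{\Gamma_0}$ | trace |
| Elasticity | symmetric gradient | $H^1(\Omega)^n$ | trace |
| Maxwell ($n=3$) | $-\operatorname{curl}$ | $H(\operatorname{curl})$ fields with $L^2$ tangential trace | tangential trace |

Let $Q$ be a damping on the corresponding space of scalar, vector or tangential boundary fields. Define $AU=W$ to mean that $U_1\in\mathcal V$, $M_2W_2=\mathcal LU_1$, and
$$\langle M_1W_1,\phi\rangle+\langle U_2,\mathcal L\phi\rangle+\langle Q\gamma U_1,\gamma\phi\rangle_\partial=0\qquad(\phi\in\mathcal V). \tag{6}$$
The state space is $L^2$ with inner product $\langle M\cdot,\cdot\rangle$. Equation (6) encodes the impedance boundary condition, which for Maxwell's equations is of Silver–Müller type.

**Theorem 3.** *Let $\Pi$ be the orthogonal projection onto $\ker A$. There are $C,c>0$ such that*
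$$\|e^{tA}-\Pi\|\le Ce^{-ct}\qquad(t\ge0)$$
*in each of the following cases:*

1. *waves with $\rho=1$ and $T=I$, under (D);*
2. *waves with $C^1$ coefficients and $\Gamma_0=\emptyset$, under (N);*
3. *Maxwell's equations with $C^1$ coefficients satisfying (E), in particular in every homogeneous medium;*
4. *elasticity in every homogeneous, possibly anisotropic, medium.*

For waves, the states $(u_t,T\nabla u)$ with $u\in H^1_{\Gamma_0}$ are orthogonal to $\ker A$, so their energy decays exponentially to zero. Condition (N) is close to necessary: for smooth coefficients, arbitrarily long geodesics inside $\Omega$ rule out uniform decay, by Gaussian beams [R]. Condition (D) is only sufficient.

### The idea

Rellich's identity contains the tangential gradient of $u$ on the boundary. Star-shapedness gives this term a good sign, and smoothness allows it to be estimated microlocally. Neither is available here.

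We replace the multiplier $\partial_eu$ by a convolution of $1_\Omega u$ along a half-line in a transversal direction $e$. The new multiplier has zero trace. It is no longer skew-adjoint, but its symmetric part can be placed at frequencies where the equation is elliptic. At those frequencies the solution is controlled by the data.

One-sided mollification and the Kramers–Kronig relation behind this construction are classical. For Theorem 2 we combine them with the defect-measure contradiction argument of Lebeau [Le].

## 2. Charts

A *chart* $(B,e)$ consists of an open ball and a unit vector with the following property. In orthonormal coordinates $x=(y,z)$ with $z=e\cdot x$,
$$\Omega\cap B=\Omega_\varphi\cap B,\qquad \Omega_\varphi=\{z>\varphi(y)\},$$
for some Lipschitz $\varphi:\mathbb R^{n-1}\to\mathbb R$. Write $\Sigma=\partial\Omega_\varphi$. We use two standard facts.

**(C1)** Every point of $\overline\Omega$ is the centre of a chart. For interior points, put $\Sigma$ outside $B$. If $(B,e)$ is a chart, so is $(B,e')$ for all $e'$ near $e$.

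**(C2)** If $e\cdot\nu\le-c<0$ almost everywhere near $x\in\partial\Omega$, then $(B,e)$ is a chart for a small ball centred at $x$. Indeed, $\partial_{e'}1_\Omega=-(e'\cdot\nu)\sigma\ge0$ near $x$ for all $e'$ near $e$. This is the cone property that characterizes Lipschitz epigraphs.

## 3. Proof of Theorem 1

Only $k^2$ occurs in (2), so we may assume $k>0$ when proving (3). First let $k\ge1$, and put
$$N=\|f\|+\|u\|_{1,k},\qquad N_\partial=\|g\|_\partial+k\|u\|_\partial .$$
For a smooth real vector field $Y$, define
$$\mathcal R(Y)=\operatorname{Re}\int_\Omega\Big(f\,Y\cdot\nabla\bar u-\sum_{j,l}\partial_jY_l\,\partial_ju\,\partial_l\bar u\Big).$$

**Lemma 4.** *Let $(B,e)$ be a chart and let $\chi\in C_c^\infty(B)$ be real. For every $L\ge2$,*
$$\mathcal R(\chi^2e)\ge-C\mathcal E,\qquad \mathcal E:=(L^{-1/2}+k^{-1})N^2+L^{5/2}N_\partial^2 .$$
*If $B\cap\Gamma_0=\emptyset$, then also $\mathcal R(\chi^2e)\le C\mathcal E$. The constant depends only on $\chi$ and the chart.*

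*Proof.* Let $v=\chi u$ and $q=\nabla(\chi u)$ in $\Omega$, and extend both by zero. By (2),
$$\langle q,\nabla\phi\rangle-k^2\langle v,\phi\rangle=\langle F,\phi\rangle+\langle G,\phi\rangle_\partial \tag{7}$$
for all $\phi\in H^1(\Omega_\varphi)$ with $\chi\phi\in H^1_{\Gamma_0}$, where
$$F=\chi f-2\nabla\chi\cdot\nabla u-u\Delta\chi,\qquad G=\chi g+u\,\partial_\nu\chi .$$
We have $\|F\|+\|q\|\le CN$ and $\|G\|_\partial\le CN_\partial$. Since $\|u\|\le N/k$,
$$\mathcal R(\chi^2e)=\operatorname{Re}\langle F,q_z\rangle+O(N^2/k), \tag{8}$$
where $q_z=e\cdot q$.

On $\mathbb R^n$ we have $\nabla v=q-b$, where
$$b=v\nu\sigma=b_0(y)\,\delta(z-\varphi(y)),\qquad b_0(y)=v|_\Sigma(y)\,(\nabla\varphi(y),-1).$$
Put $\beta=\int|b_0|^2dy$, so that $\beta\le Ck^{-2}N_\partial^2$.

In this proof, convolutions and Fourier transforms act only in $z$, with $\hat v(y,\tau)=\int e^{-i\tau z}v\,dz$. For $j\in L^1\cap L^2(\mathbb R)$,
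$$j*b=j(z-\varphi(y))\,b_0(y),\qquad \|j*b\|^2=\|j\|_{L^2}^2\,\beta. \tag{9}$$
Hence $j*v\in H^1(\mathbb R^n)$. If $j$ is supported in $[0,\infty)$, then $j*v$ vanishes below $\Sigma$. It therefore has zero trace on $\Sigma$ and is admissible in (7).

*Step 1: the multiplier.* Fix an even $\theta\in C_c^\infty(\{1<|\tau|<2\})$ with $\theta\ge0$ and $\int\theta=1$. Set
$$\Lambda=Lk,\qquad \theta_\Lambda(\tau)=\Lambda^{-1}\theta(\tau/\Lambda),\qquad \kappa(s)=\int\theta_\Lambda(\tau)e^{i\tau s}d\tau,$$
$$K=-\kappa'1_{s>0},\qquad J=-\kappa''1_{s>0},\qquad w=J*v .$$
The function $\kappa$ is real and even, with $\kappa(0)=1$. Thus $\int K=1$ and $K'=J$. With $\check J(s)=J(-s)$, we also have $J+\check J=-\kappa''$.

Testing (7) with $w$ gives
$$\langle F,w\rangle=\langle q,J*q\rangle-\langle q,J*b\rangle-k^2\langle v,J*v\rangle .$$
By (9), $\check J*b$ is supported below $\Sigma$, where $q=0$. Therefore
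$$\langle q,J*b\rangle=\langle q,(J+\check J)*b\rangle .$$
Take twice the real part, apply Plancherel's theorem, and complete the square. Since $\int|\hat b(y,\tau)|^2dy=\beta$ for every $\tau$, we obtain the exact identity
$$2\operatorname{Re}\langle F,w\rangle=\int\tau^2\theta_\Lambda(\tau)\,\big(I(\tau)-\beta\big)\,d\tau, \tag{10}$$
where
$$I(\tau)=\int\big(|\hat q-\hat b|^2-k^2|\hat v|^2\big)\,dy .$$

*Step 2: ellipticity.* We have $\hat q-\hat b=(\nabla_y\hat v,i\tau\hat v)$. On the support of $\theta_\Lambda$ we have $|\tau|\ge2k$, so
$$I(\tau)\ge\tfrac34\int|\hat q-\hat b|^2dy\ge\tfrac34\tau^2\int|\hat v|^2dy. \tag{11}$$
In particular $I\ge0$ there, and (10) gives
$$\operatorname{Re}\langle F,w\rangle\ge-C\Lambda^2\beta\ge-CL^2N_\partial^2. \tag{12}$$

If $B\cap\Gamma_0=\emptyset$, we may also test (7) with $e^{i\tau z}\hat v(y,\tau)$, multiplied by a cutoff in $z$ that equals one on $B$. This gives
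$$I(\tau)=\int\Big((\hat F+\widehat{G\sigma})\,\overline{\hat v}-\hat b\cdot\overline{(\hat q-\hat b)}\Big)dy .$$
Here $|\widehat{G\sigma}(y,\tau)|=|G(y,\varphi(y))|\sqrt{1+|\nabla\varphi|^2}$. By (11) and Cauchy–Schwarz,
$$I(\tau)\le C\big(\tau^{-2}\|\hat F(\cdot,\tau)\|_{L^2}^2+\tau^{-2}\|G\|_\partial^2+\beta\big).$$
Insert this in (10) and use $\theta_\Lambda\le C/\Lambda$ for the first term. We get
$$\operatorname{Re}\langle F,w\rangle\le C(L^{-1}N^2+L^2N_\partial^2). \tag{13}$$

*Step 3: $w$ is close to $q_z$.* Let $r(s)=\Lambda e^{-\Lambda s}1_{s>0}$. Then
$$1-\hat r=\frac{i\tau}{\Lambda+i\tau},\qquad \operatorname{Re}(1-\hat r)=|1-\hat r|^2 .$$
By (9),
$$\|r*b\|+\|K*b\|\le C(\Lambda\beta)^{1/2}\le CL^{1/2}N_\partial .$$
The function $\phi=v-r*v$ has the same trace as $v$, so it is admissible in (7). It equals $\Lambda^{-1}r*(q_z-b_z)$, so $\|\phi\|\le C\Lambda^{-1}(N+L^{1/2}N_\partial)$. The real part of (7) now gives
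$$\begin{aligned}
\|q-r*q\|^2&=k^2\|\phi\|^2+\operatorname{Re}\big(\langle F,\phi\rangle+\langle G,v\rangle_\partial-\langle q,r*b\rangle\big)\\
&\le C(L^{-1}N^2+L^2N_\partial^2).
\end{aligned}$$
Moreover $|1-\hat K|\le C\min(1,|\tau|/\Lambda)\le C|1-\hat r|$, and $w=K*(q_z-b_z)$. Hence
$$\|w-q_z\|\le C(L^{-1/2}N+LN_\partial).$$
It follows that $|\langle F,w-q_z\rangle|\le C\mathcal E$. Together with (8), (12) and (13), this proves the lemma. ∎

**Large $k$.** Patching chart directions with a partition of unity gives a smooth field $Z$ with $Z\cdot\nu\le-c<0$ almost everywhere. Add a small positive multiple of $Z$ to the field $X$ in (D). We still have $DX+DX^{\mathsf T}>0$. By (C2), $X(x)$ is now a positive multiple of a chart direction at every $x\in\overline{\Gamma_0}$.

By (C1), each point of $\overline\Omega$ lies in a ball on which $X=\sum_jX^{(j)}e_j$, where $e_1,\dots,e_n$ is a basis of chart directions. At points of $\overline{\Gamma_0}$, choose the basis and the ball so that every $X^{(j)}$ is positive. At other points, choose the ball disjoint from $\Gamma_0$, and write each $X^{(j)}$ as a difference of two positive smooth functions.

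A partition of unity of the form $\sum\psi_\alpha^2=1$ then expresses $X$ on $\overline\Omega$ as a finite sum of fields $\pm\chi^2e$. Minus signs occur only in charts disjoint from $\Gamma_0$. Lemma 4 gives $\mathcal R(X)\ge-C\mathcal E$, and therefore
$$\|\nabla u\|^2\le C\|f\|N+C\mathcal E .$$
Taking $\phi=u$ in (2) gives $k^2\|u\|^2\le\|\nabla u\|^2+\|f\|N+N_\partial^2$. Thus
$$N^2\le C\|f\|N+C(L^{-1/2}+k^{-1})N^2+CL^{5/2}N_\partial^2 .$$
Fixing $L$ large proves (3) for all large $k$.

**Bounded $k$.** Suppose that (3) fails on a compact subinterval of $(0,\infty)$. There are then $k_j\to k>0$ and solutions $u_j$ with $\|u_j\|_{1,k_j}=1$ for which the right side of (3) tends to zero. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $u\in H^1_0(\Omega)$. Since $\|\nabla u_j\|^2-k_j^2\|u_j\|^2\to0$, we have $u\ne0$.

The zero extension of $u$ solves the homogeneous Helmholtz equation off $\overline{\Gamma_0}$. Also $\overline{\Gamma_0}\ne\partial\Omega$, because $\int X\cdot\nu\,d\sigma=\int_\Omega\operatorname{div}X>0$. Analyticity forces $u=0$, a contradiction.

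**The impedance problem.** Its sesquilinear form is
$$a_k(u,\phi)=\langle\nabla u,\nabla\phi\rangle-k^2\langle u,\phi\rangle-ik\langle Qu,\phi\rangle_\partial .$$
Taking the imaginary part with $\phi=u$ gives
$$k^2\|u\|_\partial^2\le C\big(\|f\|\,|k|\|u\|+\|g\|_\partial^2\big).$$
Apply (3) with $g+ikQu$ in place of $g$, and absorb the term containing $|k|\|u\|$. This proves the estimate and uniqueness. Existence follows from the Fredholm alternative. ∎

## 4. Proof of Theorem 2

We show that a Lipschitz boundary with vanishing flux contributes no boundary term to the transport equation for semiclassical measures.

Let $h\to0$ along a sequence. Let $U_h$ be bounded in $L^2(\mathbb R^n)$, vanish outside $\Omega$, and satisfy
$$p(x,hD)U_h=h(f_h+g_h\sigma),\qquad \|f_h\|+\|g_h\|_\partial\to0. \tag{14}$$
After passing to a subsequence, $U_h$ has a semiclassical measure $\mu$ [GMMP]. This is a finite positive semidefinite matrix measure on $\overline\Omega\times\mathbb R^n$ such that
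$$\langle\Psi(x)c(hD)U_h,U_h\rangle\to\int c(\xi)\operatorname{tr}(\Psi(x)\,d\mu) \tag{15}$$
for bounded continuous matrix functions $\Psi$ and scalar $c\in C_c^\infty$.

**Proposition 5.** *The measure $\mu$ has compact support, $p\mu=0$, and $\|U_h\|^2\to\operatorname{tr}\mu(\mathbb R^{2n})$. For every scalar $a\in C^1(\mathbb R^{2n})$,*
$$\int\operatorname{tr}\big(\{p,a\}\,d\mu\big)=0. \tag{16}$$

The point is that $a$ need not vanish near $\partial\Omega$.

*Proof. Step 1: preliminaries.* There are $R,c_0>0$ such that
$$|p(x,\xi)\zeta|\ge c_0|\zeta|\qquad(|\xi|\ge R). \tag{17}$$
To see this, split $\zeta=\zeta_0+\zeta_1$ into its components in $\ker P(\xi)$ and $(\ker P(\xi))^\perp$. Constant rank gives $|\xi||\zeta_1|\le C(|p\zeta|+|\zeta|)$. Pairing $p\zeta$ with $\zeta_0$ gives $|\zeta_0|\le C(|p\zeta|+|\zeta_1|)$. These two bounds imply (17).

In a chart, the one-dimensional Sobolev inequality defines a trace on $\Sigma$ whenever $Z,\partial_eZ\in L^2(\mathbb R^n)$. The trace inequality and its dual form are
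$$\|Z\|_{L^2(\Sigma)}^2\le C\|Z\|\|\partial_eZ\|,\qquad \|b(D)(G\sigma)\|^2\le C\,\|b\|_\infty\,\|(e\cdot\xi)b\|_\infty\,\|G\|_\partial^2 . \tag{18}$$
Hence $c(hD)p(x,hD)U_h=O(h^{1/2})$ in $L^2$ for $c\in C_c^\infty$. Thus $p\mu=0$, and (17) shows that $\mu$ is supported in $|\xi|\le R$.

Fix a chart $(B,e)$ with centre $x_B$, small enough that $|M-M(x_B)|\le c_0/2$ on $B$. For real $\chi\in C_c^\infty(B)$, put $V=\chi U_h$. Then
$$p(x,hD)V=h(F+G\sigma),\qquad F=\chi f_h-iP(\nabla\chi)U_h,\qquad G=\chi g_h. \tag{19}$$

*Step 2: no mass escapes to infinite frequency.* Let $c\in C_c^\infty$ satisfy $0\le c\le1$ and $c=1$ on $|\xi|\le L$, where $L\ge R$. Write $c_h=c(hD)$.

Let $P^\dagger(\xi)$ be the Moore–Penrose inverse of $P(\xi)$. By constant rank it is smooth for $\xi\ne0$. It is also odd and homogeneous of degree $-1$. Put
$$S=h^{-1}MV+F,\qquad Y=P^\dagger(D)(1-c_h)(S+G\sigma),\qquad Z=(1-c_h)V-Y .$$
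By (18), $\|Y\|\le C/L+O(h^{1/2})$, with $C$ independent of $L$. Since $P(D)V=S+G\sigma$ and $PP^\dagger P=P$, we have $P(D)Z=0$.

Let $\omega_\delta$ be an approximate identity supported in a narrow cone around $e$. Then
$$\langle S+G\sigma,\omega_\delta*Z\rangle=\langle V,P(D)(\omega_\delta*Z)\rangle=0. \tag{20}$$
We claim that $|\langle G\sigma,\omega_\delta*Z\rangle|\le C_Lh^{-1/2}$, uniformly in $\delta$. We consider the constituents of $Z$ separately.

- The function $\omega_\delta*V$ vanishes on $\Sigma$.
- The functions $c_hV$ and $P^\dagger(D)(1-c_h)S$ are $O(1)$ in $L^2$, with gradients $O_L(h^{-1})$. By (18), their mollifications have traces $O_L(h^{-1/2})$.
- The operator $P^\dagger(D)$ has an odd kernel that is smooth away from zero and homogeneous of degree $1-n$. For such kernels, the Coifman–McIntosh–Meyer theorem bounds the nontangential maximal function of $P^\dagger(D)(G\sigma)$ in $L^2(\Sigma)$ by $C\|G\|_\partial$ [CMM; HMT, §3]. This term therefore contributes $O(1)$.
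- The term $P^\dagger(D)c_h(G\sigma)$ contributes at most $C\int_{|\xi|\le C_L/h}|\xi|^{-1}|\widehat{G\sigma}|^2d\xi$. This is $O_L(h^{-1/2})$, because $n\ge2$, $\widehat{G\sigma}$ is bounded, and $G\sigma$ is bounded in $H^{-3/4}$.

This proves the claim. Let $\delta\to0$ in (20) and multiply by $h$. We obtain $\langle MV,Z\rangle=O_L(h^{1/2})$, so
$$\limsup_{h\to0}|\langle MV,(1-c_h)V\rangle|\le C/L .$$
Since $c(1-c)=0$ on $\operatorname{supp}\mu$, we also have $\langle Mc_hV,(1-c_h)V\rangle\to0$. Positivity of $M$ and a partition of unity now give
$$\limsup_{h\to0}\|(1-c_h)U_h\|^2\le C/L .$$
Consequently (15) extends to all bounded continuous symbols $c$. In particular, $\|U_h\|^2\to\operatorname{tr}\mu(\mathbb R^{2n})$.

*Step 3: multipliers with small trace.* Take a real $\theta\in C_c^\infty((R,\infty))$, and set
$$m(\tau)=\operatorname{p.v.}\!\int\frac{\theta(\lambda)}{\lambda-\tau}\,d\lambda,\qquad J(s)=1_{s>0}\int\theta(\lambda)e^{i\lambda s}d\lambda .$$
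Then $\hat J=\pi\theta+im$. The function $m$ is real and smooth, and $m(\tau)=O(1/|\tau|)$ at infinity. Its convolution kernel is bounded and rapidly decreasing.

Write $\theta_h=\theta(he\cdot D)$ and $m_h=m(he\cdot D)$. The function
$$(\pi\theta_h+im_h)V(x)=\int_0^\infty J(s)V(x-hse)\,ds$$
vanishes below $\Sigma$, and its $e$-derivative lies in $L^2$. Its trace is therefore zero. That is,
$$m_hV=i\pi\,\theta_hV\quad\text{on }\Sigma. \tag{21}$$

The right side involves only frequencies where (17) holds. Thus
$$\begin{aligned}
c_0\|\theta_hV\|&\le\|p(x_B,hD)\theta_hV\|\\
&\le\|p(x,hD)\theta_hV\|+\tfrac{c_0}2\|\theta_hV\|+O(h).
\end{aligned}$$
The error $O(h)$ accounts for the tail of $\theta_hV$ outside $B$. We have $\|[\theta_h,M]\|=O(h)$, so (18) and (19) yield
$$\|\theta_hV\|\le C(h+h^{1/2}\|G\|_\partial).$$
Since $\|\partial_e\theta_hV\|\le Ch^{-1}\|\theta_hV\|$, it follows from (18) and (21) that
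$$\|m_hV\|_{L^2(\Sigma)}\le C(h^{1/2}+\|G\|_\partial)\to0. \tag{22}$$

*Step 4: the commutator.* By (18) and (19), $P(hD)V$ lies in $H^{-1}(\mathbb R_z;L^2_y)$. Also $m_hV$ lies in $H^1(\mathbb R_z;L^2_y)$. Their pairing is therefore an absolutely convergent Fourier integral. It is real, because $P$ is Hermitian and $m$ is real.

Pair (19) with $m_hV$, take imaginary parts, and use (22). This gives
$$-h^{-1}\langle[m_h,M]V,V\rangle=2i\operatorname{Im}\langle F,m_hV\rangle+o(1).$$
Since $\nabla M$ is bounded and uniformly continuous, Taylor expansion under the convolution integral gives
$$[m_h,M]=-ih\,(\partial_eM)\,m'(he\cdot D)+o(h)$$
in operator norm. Insert the formula for $F$ and let $h\to0$. We obtain
$$\int\operatorname{tr}\Big(\big[\,m(e\cdot\xi)P(\nabla\chi^2)+\chi^2m'(e\cdot\xi)\,\partial_eM\,\big]d\mu\Big)=0 .$$
This is (16) for $a=\chi(x)^2m(e\cdot\xi)$.

*Step 5: density.* Let $\theta$ approximate derivatives of the Dirac mass at $2R$. The functions $(2R-\tau)^{-j}$, $j\ge1$, are then limits in $C^1[-R,R]$ of admissible functions $m$. Their span is dense in $C^1[-R,R]$, by Weierstrass approximation in the variable $(2R-\tau)^{-1}$. So we may take $m(\tau)=\tau^j$ for any $j\ge0$.

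By (C1), $e$ may vary in an open subset of the sphere. The powers $(e\cdot\xi)^j$ then span all polynomials in $\xi$. Polarization in $\chi$ and a partition of unity give (16) for every $a=\psi(x)\xi^\alpha$ with $\psi\in C_c^\infty(\mathbb R^n)$. The span of these symbols is dense in $C^1$ on compact sets. ∎

**Proof of Theorem 2.** Negative $k$ reduces to positive $k$ on replacing $P$ by $-P$ and $a(x,\xi)$ by $-a(x,-\xi)$.

If (5) fails, there is a sequence satisfying (14) with $h=1/k\to0$ and $\|U_h\|=1$. By Proposition 5, $\mu\ne0$. The density of $\mu$ with respect to $\operatorname{tr}\mu$ is positive semidefinite, with range in $\ker p$. Under (E), the integral in (16) is therefore strictly positive, a contradiction.

In case (4), $\ker p$ is nontrivial exactly on $\{H=0\}$. There it is spanned by $\zeta=(1,-T\xi)$, or by $(1,T\xi)$ if $P$ has been replaced by $-P$. Hence $\mu=\zeta\zeta^*\mu_0$, where $\mu_0$ is a nonzero compactly supported positive measure. Direct calculation gives
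$$\zeta^*\{p,a\}\zeta=\nabla_\xi H\cdot\nabla_xa-\nabla_xH\cdot\nabla_\xi a .$$
By (16), $\mu_0$ is a stationary solution of the continuity equation for the continuous Hamiltonian field of $H$.

The superposition principle [AGS, Theorem 8.2.1] provides a measure on Hamiltonian trajectories over $[0,\ell]$ whose marginal at every time is $\mu_0$. Almost every such trajectory lies in $\operatorname{supp}\mu_0$ at all rational times, and hence at all times. This contradicts (N). ∎

## 5. Proof of Theorem 3

**Generation.** Taking $\phi=U_1$ in (6) gives
$$-\operatorname{Re}\langle MAU,U\rangle=\operatorname{Re}\langle Q\gamma U_1,\gamma U_1\rangle_\partial\ge c\|\gamma U_1\|_\partial^2. \tag{23}$$
The form
$$\langle M_1u,\phi\rangle+\langle M_2^{-1}\mathcal Lu,\mathcal L\phi\rangle+\langle Q\gamma u,\gamma\phi\rangle_\partial$$
is coercive on $\mathcal V$, by Korn's inequality in the elastic case. Thus $I-A$ is onto, and $A$ generates a contraction semigroup. The subspace $\ker A$ reduces this semigroup.

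Let $A_1$ be the part of $A$ in $(\ker A)^\perp$. By the Gearhart–Prüss theorem [Pr], it suffices to show that $A_1$ has a uniformly bounded resolvent on $i\mathbb R$. This follows from the next three facts.

**A lower bound at high frequency.** We claim that $\|U\|\le C\|(A+ik)U\|$ for large $|k|$.

In cases 2–4, $A$ is a restriction of $-iM^{-1}P(D)$, where
$$-iP(D)=\begin{pmatrix}0&-\mathcal L^*\\ \mathcal L&0\end{pmatrix}$$
and $\mathcal L^*$ is the formal adjoint. The symbol has constant rank: $2$ for waves, $2n$ for elasticity, and $4$ for Maxwell's equations. Equation (6) and integration by parts give $\|P(\nu)U\|_\partial\le C\|\gamma U_1\|_\partial$. By (23),
$$\|P(\nu)U\|_\partial^2\le C\|(A+ik)U\|\,\|U\| .$$
Theorem 2 now proves the claim.

In case 1, write $(A+ik)U=f=(f_1,f_2)$. Then
$$a_k(U_1,\phi)=ik\langle f_1,\phi\rangle+\langle f_2,\nabla\phi\rangle .$$
Put $a_k^+=a_k+2k^2\langle\cdot,\cdot\rangle$. The imaginary part of $a_k^+(u,u)$ controls $|k|\|u\|_\partial^2$, so $|a_k^+(u,u)|\ge c\|u\|_{1,k}^2$. By Lax–Milgram, the same equation with $a_k^+$ in place of $a_k$ has a solution $u_0$ with $\|u_0\|_{1,k}\le C\|f\|$.

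Now $a_k(U_1-u_0,\phi)=2k^2\langle u_0,\phi\rangle$. Theorem 1 gives $\|U_1\|_{1,k}\le C|k|\|f\|$. Since $ikU_2=f_2-\nabla U_1$, the claim follows.

**$A_1$ has compact resolvent.** Consider a bounded subset of $D(A_1)$.

For waves and elasticity, $U_1$ is bounded in $H^1$. The kernel of $A$ contains every $(0,W_2)$ with $W_2\perp\mathcal L\mathcal V$, and $\mathcal L\mathcal V$ is closed by Poincaré's or Korn's inequality. Hence $M_2U_2=\mathcal L\phi$, where $\phi\in\mathcal V$ depends linearly and boundedly on $U_2$. Equation (6) gives
$$\|U_2\|^2\le C\|U\|_{D(A)}\big(\|\phi\|+\|\phi\|_\partial\big).$$
Apply this to differences, and use the compactness of the maps from $H^1(\Omega)$ to $L^2(\Omega)$ and to $L^2(\partial\Omega)$.

For Maxwell's equations, $\ker A$ contains all pairs of gradients of functions in $C_c^\infty(\Omega)$. Hence $\operatorname{div}(M_jU_j)=0$ for $j=1,2$. The fields, their curls and their tangential traces are bounded in $L^2$. Such a set of fields is relatively compact in $L^2$ on a bounded Lipschitz domain [PS].

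**$A_1$ has no imaginary eigenvalue.** Zero is excluded by definition. Suppose that $AU=ikU$ with $k\in\mathbb R\setminus\{0\}$. By (23), $\gamma U_1=0$. The zero extension of $U$ therefore solves the homogeneous system across $\partial\Omega\setminus\overline{\Gamma_0}$, which is nonempty.

Unique continuation for Lipschitz coefficients gives $U=0$ for waves [H, §17.2] and for Maxwell's equations [NW]. For homogeneous elasticity, $(P(\xi)+kM)\hat U=0$. The entire function $\hat U$ then vanishes near the origin, so again $U=0$. ∎
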